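\documentclass[11pt]{amsart}
\usepackage[left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\fl}{Fl}
\DeclareMathOperator{\gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\codim}{codim}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
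\newtheorem{prob}[theorem]{Problem}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Tilted Richardson Varieties in Arbitrary Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tilted Richardson varieties are the two-point curve neighborhoods of minimal degree. Gao, Gao and Gao described them in the complete flag variety $\mathrm{Fl}_n$. For every flag variety $G/P$, we give linear equations for these varieties and stratify them by smooth pieces indexed by tilted intervals. We prove that they have rational singularities and represent the lowest term of a product in quantum $K$-theory. Rational singularities persist in every degree whose excess over the minimal one is cominuscule.

For $G/B$, we identify tilted Richardson varieties with the affine models of He and Yu. We deduce the conjecture of Gao, Gao and Gao that the totally nonnegative part in $\mathrm{Fl}_n$ is a regular CW complex.

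Finally, we show that the theory does not extend to all degrees. Curve neighborhoods in $\mathrm{Fl}_n$ need not be normal or Cohen--Macaulay, and testing membership in them is NP-hard.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of \emph{Schubert calculus} on a flag variety $X=G/P$ can be phrased in terms of the \emph{Richardson varieties} $\Omega_u\cap X_v$. They represent products of Schubert classes, they are stratified by Bruhat intervals, and they have rational singularities. In \emph{quantum Schubert calculus} their place is taken by the \emph{two-point curve neighborhoods} $\Gamma_d(\Omega_u,X_v)$, which are swept out by the rational curves of degree $d$ meeting both Schubert varieties. Such a neighborhood is nonempty exactly when $d$ is at least a \emph{minimal degree} $d_{u,v}$. We call
\[\cT_{u,v}:=\Gamma_{d_{u,v}}(\Omega_u,X_v)\]
a \emph{tilted Richardson variety}.

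When $X$ is cominuscule, Buch, Chaput, Mihalcea and Perrin \cite{BCMP18} proved that all two-point curve neighborhoods have rational singularities and compute the $K$-theoretic Gromov--Witten invariants. For other $X$, one-point neighborhoods and neighborhoods of lines were treated in \cite{BM15,LM}. Gao, Gao and Gao \cite{GGG} described $\cT_{u,v}$ for $X=\fl_n$ by rank conditions. They stratified it by the tilted Bruhat intervals of \cite{BFP}, computed its cohomology class, and asked for a membership criterion in every degree.

\begin{prob}\label{prob:1}
For which flag varieties and degrees can two-point curve neighborhoods be described explicitly, and when do they share the geometry of Richardson varieties?
\end{prob}

He and Yu \cite{HY} attached an affine Richardson variety to each tilted Bruhat interval in every Lie type, building on \cite{LS}. Their models are abstract varieties with a continuous map to $G/B$. They conjecture that the image is a subvariety independent of the model, equal in type $A$ to that of \cite{GGG}. They also conjecture that the tilted $R$-polynomials of the two papers agree. The totally nonnegative parts of their models are regular CW complexes, while the same statement for the varieties in $\fl_n$ is a conjecture of \cite{GGG}.

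\begin{prob}\label{prob:2}
Compare the affine models with the curve neighborhoods, and determine the topology of the totally nonnegative tilted Richardson varieties in $\fl_n$.
\end{prob}

Our first main theorem extends the geometric results of \cite[Theorems~1.4 and~1.7]{GGG} from $\fl_n$ to all flag varieties. It adds smoothness of the strata, control of the singularities, and $K$-theory.

\begin{theorem}\label{thm:A}
Let $X=G/P$ be any flag variety and let $u,v\in W^P$.
\begin{enumerate}
\item For every ample weight $\lambda$, the set $\cT_{u,v}$ is the intersection of $X\subseteq\P(V_{2\lambda})$ with the linear space $\P(E(2\lambda))$ of Definition~\ref{def:E}.
\item The torus fixed points of $\cT_{u,v}$ are indexed by the tilted interval $[u,v]$.
\item There is a stratification $\cT_{u,v}=\bigsqcup_{[a,b]\subseteq[u,v]}\cT^\circ_{a,b}$. Each $\cT^\circ_{a,b}$ is smooth and irreducible of dimension $\ell(b)-\ell(a)+c_1(d_{a,b})$, and its closure is $\cT_{a,b}$.
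\item $\cT_{u,v}$ is normal and Cohen--Macaulay, with rational singularities.
\item The lowest term of $[\Omega_u]\star[X_v]$ in quantum cohomology is $q^{d_{u,v}}[\cT_{u,v}]$. The lowest term of $[\cO_{\Omega_u}]\star[\cO_{X_v}]$ in equivariant quantum $K$-theory is $q^{d_{u,v}}[\cO_{\cT_{u,v}}]$.
\end{enumerate}
\end{theorem}

The main new ingredient is an orthogonality relation. The Taylor coefficients of all minimal curves from $\Omega_u$ to $X_v$ lie in fixed, mutually orthogonal subspaces. As a result, the minimal curves are orbits of a single $\C^*$-action on $\cT_{u,v}$, and one point of such a curve determines it.

Our second main theorem leaves the minimal degree. Given $d\ge d_{u,v}$, let $S$ be the set of simple roots at which $d-d_{u,v}$ is nonzero. Let $Q\supseteq P$ be the parabolic subgroup obtained by adding $S$ to the Levi factor of $P$. We call $d$ \emph{tame} if $Q/P$ is a product of cominuscule varieties, possibly a point. The minimal degree is always tame, and every $d\ge d_{u,v}$ is tame when $X$ is cominuscule. On a partial flag variety of type $A$, tameness means that $S$ contains no two consecutive steps of the flag.

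\begin{theorem}\label{thm:B}
If $d$ is tame, then $\Gamma_d(\Omega_u,X_v)$ is normal and Cohen--Macaulay with rational singularities, and the map $\ev_3:GW_d(\Omega_u,X_v)\to\Gamma_d(\Omega_u,X_v)$ is cohomologically trivial.
\end{theorem}

For cominuscule $X$ this is due to \cite{BCMP18}. Our proof is uniform and uses Hecke modifications along a parabolic reduction, a device familiar from geometric Eisenstein series \cite{BG}. It is inspired by the relation between projected Richardson varieties and affine Schubert varieties in \cite{KLS,HL}. Kato \cite{Kato} proved normality for Richardson varieties in spaces of quasi-maps, which are closely related to the varieties above. We do not use his result.

Our third main theorem answers Problem~\ref{prob:2}.

\begin{theorem}\label{thm:C}
Let $P=B$.
\begin{enumerate}
\item As a stratified variety, $\cT_{u,v}$ is isomorphic to the affine model of \cite{HY}. The loop evaluation map of Section~\ref{sec:eval} sends the model onto $\cT_{u,v}$.
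\item For $\fl_n$, the tilted $R$-polynomials of \cite{GGG} and \cite{HY} coincide.
\item For $\fl_n$, the totally nonnegative part $\cT^{\ge0}_{u,v}$ of \cite{GGG} is the closure of $\cT_{u,v}^{>0}$. It is a regular CW complex homeomorphic to a closed ball, and its face poset is the poset of subintervals of $[u,v]$.
\end{enumerate}
\end{theorem}

The topological input for (3) is the regularity theorem of Bao and He \cite{BH}, as in \cite{HY}. What we supply is the isomorphism and a comparison of signs.

One would like Theorem~\ref{thm:B} in every degree, together with a membership test by rank conditions. Our fourth main theorem shows that this fails once the excess involves two consecutive steps.

\begin{theorem}\label{thm:D}
The following hold for two-step flag varieties $\fl(l,m;n)$.
\begin{enumerate}
\item Some two-point curve neighborhood is neither normal nor Cohen--Macaulay.
\item Given $u$, $v$, $d$ and a flag represented by a $0/1$ matrix, it is NP-hard to decide whether the flag lies in $\Gamma_d(\Omega_u,X_v)$.
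\item For each $r\ge1$ there is an example in which $\ev_3$ is generically finite of degree $\frac1{r+1}\binom{2r}{r}$.
\end{enumerate}
Parts (1) and (2) also hold for complete flag varieties $\fl_n$.
\end{theorem}

Thus the membership problem of \cite[\S2.3.3]{GGG} has no polynomial-time solution unless $\mathrm P=\mathrm{NP}$.

Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:eq} gives the equations and the stratification. Section~\ref{sec:hecke} proves Theorem~\ref{thm:B} and completes Theorem~\ref{thm:A}. Sections~\ref{sec:affine} and~\ref{sec:wild} prove Theorems~\ref{thm:C} and~\ref{thm:D}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flag Varieties}
All varieties are complex. Let $G$ be simple and simply connected, with $T\subset B\subseteq P$ and opposite Borel subgroup $B^-$. Let $N$ and $N^-$ be the unipotent radicals of $B$ and $B^-$. The $T$-fixed points of $X=G/P$ are the points $e_w$ for $w\in W^P$. The cells $X_v^\circ=Be_v$ and $\Omega_u^\circ=B^-e_u$ have closures $X_v$ and $\Omega_u$. Degrees $d\in H_2(X,\Z)$ are compared coordinatewise in the basis of Schubert curves, and $c_1(d):=\int_dc_1(T_X)$.

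A dominant weight $\lambda$ is \emph{ample} if its stabilizer is $W_P$. It gives an embedding $X\subseteq\P(V_\lambda)$, in which a curve of degree $d$ has degree $\lambda(d)$. The function $\lambda(d)$ is strictly increasing in $d$. We write $\hat x$ for a nonzero vector over $x\in X$. By a theorem of Kostant (see \cite{Lich}), the cone over $X$ is
\begin{equation}\label{eq:kostant}
\hat X=\{\xi\in V_\lambda:\xi\otimes\xi\in V_{2\lambda}\subseteq V_\lambda\otimes V_\lambda\}.
\end{equation}
A map $f:\P^1\to X$ of degree $d$ has a \emph{lift} $\hat f(z)=\sum_{i=0}^{\lambda(d)}f_iz^i$, unique up to a scalar, with $f_0$ over $f(0)$ and $f_{\lambda(d)}$ over $f(\infty)$.

Let $K\subset G$ be the standard compact form and let $T_K=T\cap K$. Fix a $K$-invariant Hermitian product on $V_\lambda$. The adjoint operation $*$ exchanges $B$ and $B^-$. Let $\xi_w$ be a unit vector over $e_w$, and put $\Delta_w=\langle\,\cdot\,,\xi_w\rangle$. Extremal weight spaces are lines, and $\Delta_w$ has no zeros on $X_w^\circ\cup\Omega_w^\circ$. Hence:
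\begin{equation}\label{eq:obs}
\text{a $T$-stable subspace containing $\hat x$ for some $x\in X_w^\circ\cup\Omega_w^\circ$ contains $\xi_w$.}
\end{equation}

\subsection{Curve Neighborhoods and Tilted Intervals}
Put
\[GW_d(\Omega_u,X_v)=\ev_1^{-1}(\Omega_u)\cap\ev_2^{-1}(X_v)\subseteq\overline M_{0,3}(X,d),\]
so that $\Gamma_d(\Omega_u,X_v)$ is its image under $\ev_3$. Let $M_d^\circ(u,v)$ be the variety of maps $f:\P^1\to X$ of degree $d$ with $f(0)\in\Omega_u^\circ$ and $f(\infty)\in X_v^\circ$. We mark the points $0,\infty,1$, so that $\ev_3(f)=f(1)$. Below, a \emph{curve} is the image of a genus zero stable map.

\begin{prop}\label{prop:known}
Let $u,v\in W^P$.
\begin{enumerate}
\item \textup{\cite{FW,Pos,BCLM}} There is a degree $d_{u,v}$ such that $GW_d(\Omega_u,X_v)\neq\emptyset$ if and only if $d\ge d_{u,v}$. For $P=B$ it is the weight of a shortest path from $u$ to $v$ in the quantum Bruhat graph.
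\item \textup{\cite[\S3]{BCMP13}} For $d\ge d_{u,v}$, the projective variety $GW_d(\Omega_u,X_v)$ is irreducible and unirational, has rational singularities, and has dimension $\ell(v)-\ell(u)+c_1(d)$. By Kleiman transversality, $M_d^\circ(u,v)$ is a smooth dense open subset.
\item \textup{\cite[Theorem~3.1]{BM11}, \cite[\S2]{BCMP18}} Let $g:Y\to Z$ be a surjection of projective varieties with rational singularities, with rationally connected general fibers. Then $g$ is \emph{cohomologically trivial}: $g_*\cO_Y=\cO_Z$ and $R^ig_*\cO_Y=0$ for $i>0$.
\end{enumerate}
\end{prop}

We abbreviate $M^\circ_{u,v}=M^\circ_{d_{u,v}}(u,v)$ and define $\cT^\circ_{u,v}:=\{f(1):f\in M^\circ_{u,v}\}$.

\begin{lemma}\label{lem:join}
\begin{enumerate}
\item Each point of $\Omega_a$ is joined to $\Omega_u$ by a curve of degree $d_{u,a}$. Each point of $X_b$ is joined to $X_v$ by a curve of degree $d_{b,v}$. In particular $d_{u,v}\le d_{u,w}+d_{w,v}$.
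\item If $\pi:X\to G/Q$ is a projection and $\bar u,\bar v$ are the images of $u,v$, then $\pi_*d_{u,v}=d_{\bar u,\bar v}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The union of the curves of degree $d_{u,a}$ meeting $\Omega_u$ is closed and $B^-$-stable, and it meets $X_a$. So it contains some $e_{a'}$ with $a'\le a$, and hence $\Omega_{a'}\supseteq\Omega_a$. The second claim is symmetric. For the inequality, glue two curves at $e_w$.

(2) Projecting a curve gives $\pi_*d_{u,v}\ge d_{\bar u,\bar v}$. Conversely, a map in $M^\circ_{\bar u,\bar v}$ lifts to $X$, because $\pi$ is proper and Zariski locally trivial. The two ends of the lift can be joined to $\Omega_u$ and $X_v$ inside fibers of $\pi$.
\end{proof}

\begin{defin}
The \emph{tilted interval} $[u,v]$ is the set of $w\in W^P$ with $d_{u,w}+d_{w,v}=d_{u,v}$. We write $[a,b]\subseteq[u,v]$ when $d_{u,a}+d_{a,b}+d_{b,v}=d_{u,v}$.
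\end{defin}

For $P=B$ these are the tilted Bruhat intervals of \cite{BFP} and their subintervals, by \cite[Lemma~1]{Pos}.

\subsection{Affine Richardson Varieties}\label{sec:prelim-aff}
Put $\eps=z^{-1}$ and
\[\cI=\{g\in G[[\eps]]:g|_{\eps=0}\in B\},\qquad \cI^-=\{g\in G[z]:g(0)\in B^-\}.\]
The affine flag variety is $\cF=G((\eps))/\cI$. Let $\cU^-\subset\cI^-$ be the subgroup with $g(0)\in N^-$. For $w$ in the affine Weyl group, $w\,\cU^-\cI/\cI\cong\cU^-$ is an open \emph{chart} around $w$.

For $w\le w'$, let $R^\circ_{w,w'}=(\cI^-w\cI\cap\cI w'\cI)/\cI$, with closure $R_{w,w'}$. This closure is the intersection of the corresponding Schubert and opposite Schubert varieties. It is irreducible and projective of dimension $\ell(w')-\ell(w)$, and it is normal with rational singularities \cite{KS,Kum}.

The totally nonnegative part $\cF_{\ge0}$ is the closure of the orbit of the base point under the monoid generated by the Chevalley generators $y_i(t)$ with $t\ge0$. Put $R^{>0}_{w,w'}=R^\circ_{w,w'}\cap\cF_{\ge0}$ and $R^{\ge0}_{w,w'}=R_{w,w'}\cap\cF_{\ge0}$.

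\begin{theorem}[\cite{BH}]\label{thm:BH}
The set $R^{>0}_{w,w'}$ is an open cell of dimension $\ell(w')-\ell(w)$. It lies in the chart around every element of the Bruhat interval $[w,w']$. Its closure is $R^{\ge0}_{w,w'}$, which is a regular CW complex homeomorphic to a closed ball, with one cell for each subinterval of $[w,w']$.
\end{theorem}

\section{Equations and Stratification of Tilted Richardson Varieties}\label{sec:eq}

This section proves parts (1)--(3) of Theorem~\ref{thm:A}. Fix an ample weight $\lambda$ and write $V=V_\lambda$.

\subsection{Osculating Filtrations}
Let $U_k\subset U(\mathfrak g)$ be the span of the products of at most $k$ elements of $\mathfrak g$. Define
\[V^u(k):=U_k\,U(\mathfrak b^-)\,\xi_u,\qquad V_v(k):=U_k\,U(\mathfrak b)\,\xi_v.\]
For $k=0$ these are the Demazure modules spanned by the cones over $\Omega_u$ and $X_v$. Since $U_k$ is invariant under the adjoint action, $V^u(k)$ is $B^-$-stable and $V_v(k)$ is $B$-stable.

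\begin{lemma}\label{lem:taylor}
Let $f:\P^1\to X$ have lift $\sum_{i=0}^mf_iz^i$, with $f(0)\in\Omega_u$ and $f(\infty)\in X_v$. Then $f_i\in V^u(i)\cap V_v(m-i)$.
\end{lemma}
\begin{proof}
Formally near $0$ we have $\hat f(z)=c(z)\exp(z\eta(z))f_0$, with $c\in\C[[z]]$ and $\eta\in\mathfrak g[[z]]$. The coefficient of $z^i$ lies in $U_if_0\subseteq V^u(i)$. The same argument applies at $\infty$.
\end{proof}

\begin{lemma}\label{lem:orth}
\begin{enumerate}
\item If $k+l<\lambda(d_{u,v})$, then $V^u(k)\perp V_v(l)$.
\item $\xi_a\in V^u(k)$ if and only if $k\ge\lambda(d_{u,a})$. Likewise, $\xi_b\in V_v(l)$ if and only if $l\ge\lambda(d_{b,v})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Taking adjoints gives $\langle V_v(l),V^u(k)\rangle\subseteq\Delta_u(V_v(k+l))$. The space $V_v(k+l)$ is spanned by the vectors $\eta^i\hat x$ with $\eta\in\mathfrak g$, $x\in X_v$ and $i\le k+l$. So it suffices to show that, for $\gamma(s)=\exp(s\eta)\hat x$, the order $e$ of $\Delta_u(\gamma(s))$ at $s=0$ is at least $\lambda(d_{u,v})$. We may assume that $e$ is finite.

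Let $N_u$ be the conjugate by $\dot u$ of the unipotent radical of the parabolic opposite to $P$. It acts simply transitively on $\{\Delta_u\ne0\}\subset X$. Therefore
\[\gamma(s)=\Delta_u(\gamma(s))\,n(s)\xi_u\qquad\text{for some }n\in N_u((s)).\]
Induction along a central series shows that $N_u((s))=N_u[[s]]\cdot N_u[s^{-1}]$. Also $N_u=(N_u\cap B)(N_u\cap B^-)$. So we can write $n=n_+n_-$, where $n_+\in N_u[[s]]$ has $n_+(0)\in B$ and $n_-\in N_u[s^{-1}]$ has $n_-(\infty)\in B^-$. Then
\[n_-(s)\xi_u=\Delta_u(\gamma(s))^{-1}\,n_+(s)^{-1}\gamma(s).\]
The left side is a nowhere vanishing polynomial in $s^{-1}$ whose constant term lies over $\Omega_u$. The right side shows that it has degree $e$, with leading coefficient over $X_v$. It thus defines a curve of $\lambda$-degree $e$ joining $\Omega_u$ to $X_v$, and so $e\ge\lambda(d_{u,v})$.

(2) If $k<\lambda(d_{u,a})$, then $V^u(k)\perp\xi_a$ by (1). If $k=\lambda(d_{u,a})$, take $f\in M^\circ_{u,a}$. By Lemma~\ref{lem:taylor} its top coefficient lies in $V^u(k)$, and \eqref{eq:obs} gives $\xi_a\in V^u(k)$. The second statement is symmetric.
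\end{proof}

\subsection{Linear Equations}

\begin{defin}\label{def:E}
Let $m=\lambda(d_{u,v})$. For $0\le k\le m$ put $E_k:=V^u(k)\cap V_v(m-k)$. These spaces are pairwise orthogonal by Lemma~\ref{lem:orth}(1). Put
\[E=E(\lambda):=\bigoplus_{k=0}^mE_k\subseteq V,\]
and let $z\in\C^*$ act on $E_k$ by $z^k$.
\end{defin}

\begin{prop}\label{prop:orbit}
Let $[a,b]\subseteq[u,v]$ and $f\in M^\circ_{a,b}$. Then $\hat f(1)\in E$ and
\[z\cdot\hat f(1)=z^{\lambda(d_{u,a})}\hat f(z).\]
\end{prop}
\begin{proof}
Put $k=\lambda(d_{u,a})$ and $l=\lambda(d_{b,v})$, so that $\hat f$ has degree $m-k-l$. By Lemma~\ref{lem:orth}(2), $V^a(0)\subseteq V^u(k)$ and $V_b(0)\subseteq V_v(l)$. Lemma~\ref{lem:taylor} now gives
\[f_i\in V^a(i)\cap V_b(m-k-l-i)\subseteq V^u(k+i)\cap V_v(m-k-i)=E_{k+i}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)--(3)]
Write $E'=E(2\lambda)$ and $Y=\{x\in X:\hat x\otimes\hat x\in E'\}$. We show that
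\[\cT_{u,v}\subseteq Y\subseteq\bigcup_{[a,b]\subseteq[u,v]}\cT^\circ_{a,b}\subseteq\cT_{u,v}.\]
The first inclusion follows from Proposition~\ref{prop:orbit} for $2\lambda$, since $\cT^\circ_{u,v}$ is dense in $\cT_{u,v}$. For the third, attach the curves of Lemma~\ref{lem:join}(1) to the ends of $f\in M^\circ_{a,b}$.

For the second, split both filtrations at once. That is, write $V=\bigoplus V_{k,l}$ with
\[V^u(k)=\bigoplus_{k'\le k,\ l}V_{k',l},\qquad V_v(l)=\bigoplus_{k,\ l'\le l}V_{k,l'}.\]
By Lemma~\ref{lem:orth}(1), $V_{k,l}=0$ for $k+l<m$, and so $E_k=V_{k,m-k}$. By the Leibniz rule, $E'_i$ lies in the sum of those $V_{k,l}\otimes V_{k',l'}$ with $k+k'\le i$ and $l+l'\le2m-i$. These inequalities force $k+l=k'+l'=m$ and $k+k'=i$. Hence $E'$ is a graded subspace of $E\otimes E$.

Now let $x\in Y$. Then $\hat x\in E$, and $\phi(z)=z\cdot\hat x$ satisfies $\phi(z)\otimes\phi(z)\in E'\subseteq V_{2\lambda}$. By \eqref{eq:kostant}, $\phi$ defines a map $f:\P^1\to X$ with $f(1)=x$. Say $f(0)\in\Omega_a^\circ$ and $f(\infty)\in X_b^\circ$. Let $z^k$ and $z^{m-l}$ be the extreme powers occurring in $\phi$, so that $\lambda(\deg f)=m-k-l$. By \eqref{eq:obs} and Lemma~\ref{lem:orth}(2), $\lambda(d_{u,a})\le k$ and $\lambda(d_{b,v})\le l$. In the chain
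\[d_{u,v}\le d_{u,a}+d_{a,b}+d_{b,v}\le d_{u,a}+\deg f+d_{b,v},\]
the last term therefore has $\lambda$-degree at most $m$. So both inequalities are equalities, which means that $[a,b]\subseteq[u,v]$ and $f\in M^\circ_{a,b}$. This proves the second inclusion, and hence (1).

By Proposition~\ref{prop:orbit}, the point $f(1)$ determines $f$, and hence $a$ and $b$. So the union is disjoint. The map $f\mapsto\hat f$ is an immersion of $M^\circ_{u,v}$ into the projective space of polynomials of degree at most $m$. Its image lies in $\P(\bigoplus z^kE_k)$, which evaluation at $1$ identifies with $\P(E)$. Thus $\ev_3$ maps $M^\circ_{u,v}$ isomorphically onto a dense open subset $\cT^\circ_{u,v}$ of $\cT_{u,v}$. Applying this to each pair $(a,b)$, together with Proposition~\ref{prop:known}(2), gives (3).

Finally, each $E_k$ is $T$-stable. If $e_w\in\cT_{u,v}$, then $\xi_w$ is therefore homogeneous, the map $f$ above is constant, and $a=b=w$. So $w\in[u,v]$. Conversely, $\cT^\circ_{w,w}=\{e_w\}$. This proves (2).
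\end{proof}

We record what the later sections need.

\begin{cor}\label{cor:action}
There is an algebraic $\C^*$-action on $\cT_{u,v}$, independent of $\lambda$, such that $f(z)=z\cdot f(1)$ for all $[a,b]\subseteq[u,v]$ and $f\in M^\circ_{a,b}$. For $x\in\cT_{u,v}$ and $a\in[u,v]$,
\[\Delta_a(z\cdot\hat x)=z^{\lambda(d_{u,a})}\Delta_a(\hat x),\qquad\text{and}\qquad\|z\cdot\hat x\|=\|\hat x\|\ \text{ if }|z|=1.\]
\end{cor}
\begin{proof}
The action on $\P(E)$ preserves each stratum and has the stated orbits, by Proposition~\ref{prop:orbit}. The formulas hold because $\xi_a\in E_{\lambda(d_{u,a})}$ and the $E_k$ are orthogonal.
\end{proof}

\section{Singularities and Quantum Schubert Calculus}\label{sec:hecke}

We first attach to every curve neighborhood a variety of jets that has rational singularities. We then show that in tame degrees the two varieties are isomorphic. In this section $G$ is replaced by its adjoint quotient, which does not change $X$.

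\subsection{Hecke Modifications}
Let $\Bun=[\cI^-\backslash G((\eps))/\cI]$ be the smooth stack of $G$-bundles on $\P^1$ with a reduction to $B^-$ at $0$ and to $B$ at $\infty$. By the Birkhoff decomposition, its points $\cE_\beta$ are indexed by the extended affine Weyl group. Each point is locally closed, and a quasi-compact open substack has finitely many points. The automorphism group $A_\beta=\cI^-\cap\beta\cI\beta^{-1}$ is connected and solvable. The trivial bundle $\cE_1$ is an open point, with $A_1=T$.

Let $t=z-1$, and let $\mu$ be the sum of the fundamental coweights of the simple roots outside the Levi factor of $P$. Put
\[\gr^\mu=G[[t]]\,t^{-\mu}G[[t]]/G[[t]].\]
A point of $\gr^\mu$ is a modification of $\cE_1$ at $z=1$, so there is a map $\mathsf h:\gr^\mu\to\Bun$. Let $Z_\beta^\circ$ and $Z_\beta$ be the preimages of the point $\cE_\beta$ and of its closure.

\begin{lemma}\label{lem:Z}
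$Z_\beta$ is the closure of $Z^\circ_\beta$, and it has rational singularities.
\end{lemma}
\begin{proof}
Consider the Hecke stack of pairs of objects of $\Bun$ related by a modification of exactly this type at $1$. Both of its projections to $\Bun$ are smooth. The map $\mathrm{pt}\to\Bun$ given by $\cE_1$ is smooth, because $\cE_1$ is open. By base change and composition, $\mathsf h$ is smooth. In particular it is open, which gives the first claim.

Each Schubert cell $\cI w\cI/\cI$ maps smoothly to $\Bun$, since $\operatorname{Lie}\cI+\operatorname{Lie}\cI^-=\mathfrak g((\eps))$. The image contains $\cE_w$, so these maps form a smooth cover. The preimage of the closure of $\cE_\beta$ in such a cell is an open subset of $R_{\beta,w}$. (Elements of length zero identify each component of the affine flag variety with the one in Section~\ref{sec:prelim-aff}.) Having rational singularities is local in the smooth topology, so the second claim follows.
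\end{proof}

The stabilizer of $t^{-\mu}G[[t]]$ in $G[[t]]$ contains the root subgroup $x_\alpha(\C t^k)$ exactly when
\begin{equation}\label{eq:stab}
k\ge\max(0,-\langle\alpha,\mu\rangle).
\end{equation}
It contains $P[[t]]$ and reduces to $P$ modulo $t$. So there is a projection $\pr:\gr^\mu\to X$, and there is a \emph{jet map}
\[J:M_d^\circ(u,v)\to\gr^\mu,\qquad J(f)=g\,t^{-\mu}G[[t]],\quad\text{where }f(1+t)=gP,\ g\in G[[t]].\]
It satisfies $\pr J(f)=f(1)$.

\begin{prop}\label{prop:jet}
For every $d\ge d_{u,v}$ there is a $\beta$ such that the closure of $J(M_d^\circ(u,v))$ is $Z_\beta$. The general fibers of $J$ are irreducible and unirational.
\end{prop}
\begin{proof}
Since $M_d^\circ(u,v)$ is irreducible, $\mathsf hJ$ takes a constant value $\cE_\beta$ on a dense open subset. Let $M=J^{-1}(Z_\beta^\circ)$, which is such a subset.

Let $\Psi$ be the variety of isomorphisms $\psi:\cE_1\to\cE_\beta$ over $\P^1\setminus\{1\}$ that respect the Borel reductions and exhibit $\cE_\beta$ as a modification of type $t^{-\mu}$. It is an $A_\beta$-torsor over $Z^\circ_\beta$. Reading $\psi$ backwards, it is also a $T$-torsor over a nonempty open subset of the irreducible variety
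\[\gr'\cong G[[t]]\,t^{\mu}G[[t]]/G[[t]]\]
of modifications of $\cE_\beta$. So $\Psi$ is irreducible.

Put $\widetilde M=M\times_{Z_\beta^\circ}\Psi$. This is an $A_\beta$-torsor over $M$, and such torsors are Zariski locally trivial. So $\widetilde M$ is irreducible and unirational.

Regard $f$ as a $P$-reduction of $\cE_1$. For $(f,\psi)\in\widetilde M$, the reduction $\psi(f)$ extends over $1$ to a $P$-reduction of $\cE_\beta$. Its degree is $d$ shifted by a constant depending only on $\mu$. Its positions relative to the Borel reductions at $0$ and $\infty$ are $u$ and $v$. Let $\Sigma$ be the scheme of all $P$-reductions of $\cE_\beta$ with this degree and these positions.

Given $(\varrho,\psi)\in\Sigma\times\Psi$, trivialize $\cE_\beta$ over $\C[[t]]$ so that $\varrho$ is the constant reduction. Call the pair \emph{good} if the point of $\gr'$ defined by $\psi$ lies in the orbit $P[[t]]\,t^\mu G[[t]]/G[[t]]$. This orbit is open in $\gr'$, because the stabilizer of $t^\mu$ contains the arcs in the parabolic opposite to $P$. So goodness is an open condition, and for each $\varrho$ it holds for general $\psi$.

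If $(f,\psi)\in\widetilde M$, then $(\psi(f),\psi)$ is good: use the frame $gt^{-\mu}$ from the definition of $J$. Conversely, let $(\varrho,\psi)$ be good, so that $\cE_1$ has a frame $pt^\mu$ with $p\in P[[t]]$. In this frame $f=\psi^{-1}(\varrho)$ is the constant reduction, and $\cE_\beta$ is the point $t^{-\mu}p^{-1}G[[t]]=t^{-\mu}G[[t]]$. Hence $f\in M$ and $(f,\psi)\in\widetilde M$. Both constructions work in families, so $\widetilde M$ is isomorphic to the open set of good pairs.

It follows that $\widetilde M\to\Psi$ is dominant, so $J(M)$ is dense in $Z_\beta$. It also follows that $\widetilde M\to\Sigma$ is surjective, so $\Sigma$ is irreducible and unirational. The fibers of $J$ over $Z^\circ_\beta$ are open subsets of $\Sigma$.
\end{proof}

\subsection{Tame Degrees}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $\Gamma=\Gamma_d(\Omega_u,X_v)$. Let $Q$ be as in the definition of tameness, with projection $\pi:X\to G/Q$. Tameness says that $|\langle\alpha,\mu\rangle|\le1$ for every root $\alpha$ of the Levi factor of $Q$. By \eqref{eq:stab}, the point $t^{-\mu}G[[t]]$ is then fixed by the group
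\[H=\{g\in Q[[t]]:g(0)\in P\}.\]
The quotient $G[[t]]/H$ parametrizes arcs in $G/Q$ together with a lift of the central point to $X$. So $J(f)$ is a regular function of $f(1)$ and of a finite jet of $\pi f$ at $1$.

By Lemma~\ref{lem:join}(2), $\pi_*d=d_{\bar u,\bar v}$. Hence $\pi f\in M^\circ_{\bar u,\bar v}$ for $f\in M_d^\circ(u,v)$, and $\pi(\Gamma)\subseteq\cT_{\bar u,\bar v}$. Use the action of Corollary~\ref{cor:action} on $\cT_{\bar u,\bar v}$, which is a point if $Q=G$. Sending $x\in\Gamma$ to the arc $(1+t)\cdot\pi(x)$, with the lift $x$, defines a morphism $\tilde J:\Gamma\to\gr^\mu$. It satisfies
\[\pr\circ\tilde J=\mathrm{id},\qquad \tilde J(f(1))=J(f).\]
Therefore $\tilde J$ is a closed immersion, and its image is the closure of $J(M_d^\circ(u,v))$. By Proposition~\ref{prop:jet}, $\Gamma\cong Z_\beta$. By Lemma~\ref{lem:Z} it has rational singularities, and so it is normal and Cohen--Macaulay.

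Every component of a general fiber of $\ev_3$ meets the dense open set $M_d^\circ(u,v)$. There the fiber is a fiber of $J$, because $\tilde J$ is injective. So the general fibers of $\ev_3$ are irreducible and unirational, and Proposition~\ref{prop:known}(3) applies.
\end{proof}

\subsection{Gromov--Witten Invariants}
The $K$-theoretic Gromov--Witten invariants satisfy
\[I_d([\cO_{\Omega_u}],[\cO_{X_v}],\gamma)=\chi\big(GW_d(\Omega_u,X_v),\ev_3^*\gamma\big)\qquad\text{for }\gamma\in K_T(X),\]
by \cite[\S4]{BM11}. Similarly, the coefficient of $q^d$ in $[\Omega_u]\star[X_v]$ is $(\ev_3)_*[GW_d(\Omega_u,X_v)]$. Theorem~\ref{thm:B} therefore gives the following.

\begin{cor}\label{cor:gw}
Let $d$ be tame and let $\Gamma=\Gamma_d(\Omega_u,X_v)$. Then
\[I_d([\cO_{\Omega_u}],[\cO_{X_v}],\gamma)=\chi\big(X,[\cO_\Gamma]\cdot\gamma\big).\]
The coefficient of $q^d$ in $[\Omega_u]\star[X_v]$ is $[\Gamma]$ if $\dim\Gamma=\ell(v)-\ell(u)+c_1(d)$, and it is zero otherwise.
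\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:A}(4) and (5)]
The minimal degree is tame, which gives (4). The first half of (5) follows from Corollary~\ref{cor:gw} and the dimension formula in (3).

The quantum $K$-product is defined by $((\gamma_1\star\gamma_2,\gamma))=\sum_dq^dI_d(\gamma_1,\gamma_2,\gamma)$. Here the pairing $((\cdot,\cdot))$ reduces at $q=0$ to the perfect pairing $\chi(X,\gamma_1\gamma_2)$. For $\gamma_1=[\cO_{\Omega_u}]$ and $\gamma_2=[\cO_{X_v}]$, the right side is divisible by $q^{d_{u,v}}$. The quotient has constant term $\chi(X,[\cO_{\cT_{u,v}}]\cdot\gamma)$, which proves the second half.
\end{proof}

\begin{remark}
Brion \cite{Bri} proved that if $Y\subseteq X$ has rational singularities, then the coefficient of $[\cO_{\Omega_w}]$ in $[\cO_Y]\in K(X)$ is zero or has sign $(-1)^{\ell(w)-\codim Y}$. So the non-equivariant quantum $K$-theory structure constants of minimal degree have alternating signs on every $G/P$. This is the minimal-degree case of the positivity conjecture for quantum $K$-theory, stated for $\fl_n$ in \cite{LeMa}.
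\end{remark}

\section{Affine Realization and Total Positivity}\label{sec:affine}

In this section $P=B$ and $G$ is simply connected, so degrees are elements of the coroot lattice $Q^\vee$. Fix $y\in W$ and $\nu\in Q^\vee$. For $a\in[u,v]$ put
\[w_a:=a\,\eps^{-\nu-d_{u,a}}\,y^{-1}.\]
If $\nu'$ is dominant and regular, then
\begin{equation}\label{eq:len}
\ell(a\eps^{-\nu'}y^{-1})=\ell(a)+\langle2\rho,\nu'\rangle-\ell(y).
\end{equation}
Call $(\nu,y)$ \emph{admissible} if every $\nu+d_{u,a}$ is dominant and regular, and the Bruhat interval $[w_u,w_v]$ equals $\{w_a:a\in[u,v]\}$. The models of types I and III in \cite{HY} are varieties $R:=R_{w_u,w_v}$ for admissible pairs. They include the pairs $(\nu,u)$ with $\nu$ sufficiently dominant. He and Yu prove that all their models are isomorphic as stratified varieties.

\subsection{The Isomorphism}
For $a\in[u,v]$ let $\cT_a=\cT_{u,v}\cap\{\Delta_a\ne0\}$. These open sets are $\C^*$-stable by Corollary~\ref{cor:action}. Letting $z$ tend to $0$ and $\infty$ shows that $\cT^\circ_{a,b}\subseteq\cT_a\cap\cT_b$, so they cover $\cT_{u,v}$.

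For $x\in\cT_a$, write $z\cdot x=\dot a\,n_x(z)B$. Here $n_x\in N^-[z^{\pm1}]$ depends regularly on $x$. Put
\[g_x(z)=\dot a\,n_x(z)\,z^{d_{u,a}}.\]
By Corollary~\ref{cor:action}, for every ample $\lambda$,
\begin{equation}\label{eq:g}
g_x(z)\xi_1\ \text{ is a constant multiple of }\ z\cdot\hat x.
\end{equation}

\begin{theorem}\label{thm:iso}
For $\nu$ sufficiently dominant, the formula $\Phi(x)=g_x\eps^{-\nu}\dot y^{-1}\cI$ defines an isomorphism $\Phi:\cT_{u,v}\to R$. It sends $\cT^\circ_{a,b}$ onto $R^\circ_{w_a,w_b}$, and it sends $\cT_a$ onto the intersection of $R$ with the chart around $w_a$.
\end{theorem}
\begin{proof}
Let $g_x$ and $g'_x$ come from two sets $\cT_a$ and $\cT_{a'}$. Then $g_x^{-1}g_x'\in B[z^{\pm1}]$, and its $T$-component is constant by \eqref{eq:g}. Its degree in $z^{\pm1}$ is bounded independently of $x$. For $\nu$ sufficiently dominant, $\eps^\nu g_x^{-1}g'_x\eps^{-\nu}$ is therefore congruent to an element of $T$ modulo $\eps$. Its conjugate by $\dot y$ then lies in $\cI$, so $\Phi$ is a well-defined morphism to $\cF$.

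On $\cT_a$, with $\nu'=\nu+d_{u,a}$, we have
\[\Phi(x)=(\dot an_x\dot a^{-1})\,w_a\,\cI=w_a\,(\dot y\,\eps^{\nu'}n_x\eps^{-\nu'}\dot y^{-1})\,\cI.\]
For $\nu$ sufficiently dominant, the last bracket lies in $\cU^-$. It determines $n_x$, and $x=\dot an_x(1)B$. Since $\cT_a$ is closed in $\dot aN^-B/B$, the map $\Phi$ restricts to a closed immersion of $\cT_a$ into the chart around $w_a$.

Let $x\in\cT^\circ_{a,b}$. As $z\to0$, the point $z\cdot x$ tends to a point of $\Omega_a^\circ$. This means that $\dot an_x\dot a^{-1}\in\cI^-$, so $\Phi(x)\in\cI^-w_a\cI/\cI$. Using $\cT_b$ and $z\to\infty$ in the same way gives $\Phi(x)\in\cI w_b\cI/\cI$. Thus $\Phi(\cT^\circ_{a,b})\subseteq R^\circ_{w_a,w_b}$.

These target sets are disjoint, and each stratum lies in some $\cT_a$. So $\Phi$ is injective. Its image is closed and lies in $R$, since $\cT^\circ_{u,v}$ is dense. By \eqref{eq:len}, the irreducible variety $R$ has the same dimension as $\cT_{u,v}$. Hence $\Phi$ is a bijective morphism onto the normal variety $R$, and so an isomorphism, which matches the strata. Finally, $\Phi(\cT_a)$ is open and closed in the intersection of $R$ with the chart, and that intersection is irreducible.
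\end{proof}

For $\fl_n$, our closed varieties are those of \cite{GGG}, by \cite[Theorem~1.7]{GGG}. So are the open strata, which are the complements of the smaller closed varieties.

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
Both $\cT^\circ_{u,v}$ and $R^\circ_{w_u,w_v}$ have Deodhar decompositions into pieces $\C^i\times(\C^*)^j$; for the former see \cite[\S6]{GGG}. In each case the $R$-polynomial is the sum of the terms $q^i(q-1)^j$. This sum is the Hodge--Deligne polynomial of the complex variety, and the two varieties are isomorphic.
\end{proof}

In particular, the combinatorial invariance conjecture of \cite[\S6.4]{GGG} reduces to the usual one for affine Weyl groups. A proof of the latter has been announced in \cite{OAI}.

\subsection{Loop Evaluation}\label{sec:eval}
Let $LK$ be the group of loops in $G[z^{\pm1}]$ that send the unit circle into $K$. The Iwasawa decomposition identifies $\cF$ with $LK/T_K$ \cite{PS}, and so the affine Weyl group acts on $\cF$ from the right. With $\dot y\in K$, define the continuous \emph{loop evaluation map}
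\[\ev^y:\cF\to G/B,\qquad kT_K\mapsto k(1)\dot yB.\]
The next result completes the proof of Theorem~\ref{thm:C}(1).

\begin{prop}
For every admissible pair $(\nu,y)$, the map $\ev^y$ restricts to a homeomorphism $R\to\cT_{u,v}$.
\end{prop}
\begin{proof}
First let $\nu$ be sufficiently dominant. Put $H(z)=g_x(1/\bar z)^*g_x(z)\in G[z^{\pm1}]$. By \eqref{eq:g} and Corollary~\ref{cor:action}, for every ample $\lambda$ the Laurent polynomial $\langle H(z)\xi_1,\xi_1\rangle$ is a positive constant on the unit circle, hence everywhere.

So $H$ takes values in $N^-TN$, and its $T$-component is a constant $\tau^2$ with $\tau$ positive. Its $N$-component $n$ is a Laurent polynomial of degree bounded independently of $x$. On the circle $H=n^*\tau^2n$, so $k=g_xn^{-1}\tau^{-1}$ lies in $LK$. As in the proof of Theorem~\ref{thm:iso}, $\Phi(x)=k\eps^{-\nu}\dot y^{-1}\cI$. Hence $\ev^y\Phi(x)=k(1)B=x$.

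For general $\nu$ we use the following claim: if $s$ is a simple reflection and $ws>w$ for all $w\in[w_1,w_2]$, then $R_{w_1s,w_2s}=R_{w_1,w_2}\cdot s$.

To prove it, consider the fibration of $\cF$ by the projective lines of type $s$. On the line through $p\in R^\circ_{w_1,w_2}$ there is a unique point $p'$ in $\cI^-w_1s\cI/\cI$, and $p\mapsto p'$ is a bijection onto $R^\circ_{w_1s,w_2s}$. The hypothesis implies $w_1s\not\le w_2$. Embed $\cF$ using an integrable module of regular highest weight, with its contravariant Hermitian form. The extremal coordinate of $w_1s$ vanishes on $\cI w_2\cI/\cI$, so taking adjoints shows that $p\perp p'$. Thus $p'$ is the antipode of $p$ on the line, which is $p\cdot s$. Taking closures proves the claim. Comparing $T_K$-fixed points also gives $[w_1s,w_2s]=[w_1,w_2]s$.

Now take $\eta\in Q^\vee$ very dominant and put $\theta=y\eps^{-\eta}y^{-1}$. By \eqref{eq:len}, $\ell(w_a\theta)=\ell(w_a)+\ell(\theta)$ for all $a\in[u,v]$. Applying the claim along a reduced word of $\theta$ shows that $R\cdot\theta$ is the model for $(\nu+\eta,y)$. Since $\ev^y$ is invariant under the right action of $\theta$, we are reduced to the first case.
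\end{proof}

\subsection{Total Positivity}
Let $G=\mathrm{SL}_n$ and write $a[k]=\{a_1,\dots,a_k\}$. Let $<_r$ be the order $r<r+1<\dots<n<1<\dots<r-1$, and let $\le_r$ be the induced Gale order on subsets. We recall the following from \cite[\S\S3.2, 4.3, 6.5]{GGG}.

There are $r_1,\dots,r_n$ such that $a[k]\le_{r_k}b[k]$ for all $k$ and all $[a,b]\subseteq[u,v]$. For $|I|=k$, let $\Delta_I$ be the Pl\"ucker coordinate with the rows $I$ listed in the order $<_{r_k}$. It vanishes on $\cT_{u,v}$ unless $I=a[k]$ for some $a\in[u,v]$. The set $\cT^{\ge0}_{u,v}$ consists of the real flags in $\cT_{u,v}$ for which, for each $k$, all $\Delta_I$ with $|I|=k$ have weakly the same sign. Each $\cT^{>0}_{a,b}=\cT^\circ_{a,b}\cap\cT^{\ge0}_{u,v}$ is an open ball of dimension $\dim\cT_{a,b}$.

Take $y=1$ and $\nu$ sufficiently dominant. Use the pinning $y_i(t)=1+tE_{i+1,i}$ for $1\le i<n$ and $y_0(t)=1+tzE_{1,n}$. The map $\Phi$ commutes with complex conjugation, so
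\[C:=\Phi^{-1}(R^{\ge0}_{w_u,w_v})\]
is a compact set of real flags.

\begin{lemma}\label{lem:edge}
Let $b=at_{ij}$ cover $a$ in $[u,v]$, and let $i\le k<j$. Then $\Delta_{b[k]}/\Delta_{a[k]}>0$ on $C\cap\cT^\circ_{a,b}$.
\end{lemma}
\begin{proof}
The variety $\cT_{a,b}$ is the $T$-stable curve through $e_a$ and $e_b$, so the points of $\cT^\circ_{a,b}$ are $x=(1+tE_{a_j,a_i})e_a$ with $t\ne0$. Put $\delta=0$ if $a_i<a_j$, and $\delta=1$ otherwise. In the first case $d_{a,b}=0$, and in the second $d_{a,b}$ is the degree of this curve. Hence
\[z\cdot x=(1+tz^\delta E_{a_j,a_i})e_a,\qquad\Phi(x)=(1+tz^\delta E_{a_j,a_i})w_a\cI.\]
Let $\kappa$ be the number of elements of $a[k]$ in the open cyclic interval from $a_i$ to $a_j$. We have $a_i<_{r_k}a_j$, because $a[k]\le_{r_k}b[k]$. So $\Delta_{b[k]}/\Delta_{a[k]}=(-1)^\kappa t$ at $x$.

Index the basis of $\C[z^{\pm1}]^n$ by $\mathbf e_{l+mn}=z^m\mathbf e_l$ for $1\le l\le n$. A point $g\cI$ determines the lattice $gL_0$, where $L_0$ is the closed span of the $\mathbf e_c$ with $c\le0$. In this basis each $y_l(t')$ with $t'\ge0$ is a nonnegative bidiagonal matrix. So on $\cF_{\ge0}$ all Pl\"ucker coordinates of $gL_0$, with rows in increasing order, have weakly the same sign.

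Write $\nu+d_{u,a}=(\nu_1',\dots,\nu_n')$. The lattice $w_aL_0$ is the coordinate lattice of the set
\[A=\{a_l+mn:1\le l\le n,\ m<\nu'_l\}.\]
Take $m=\nu'_{k+1}$. Since $\nu'_k\ge m+2$, the residues of $A$ in the blocks $m$ and $m+1$ are exactly $a[k]$. Put $c=a_i+mn\in A$ and $c'=a_j+(m+\delta)n\notin A$. Exactly $\kappa$ elements of $A$ lie strictly between $c$ and $c'$. So for the lattice of $\Phi(x)$, the ratio of the Pl\"ucker coordinates of $(A\setminus\{c\})\cup\{c'\}$ and $A$ is also $(-1)^\kappa t$. This is positive when $x\in C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(3)]
By Theorems~\ref{thm:BH} and~\ref{thm:iso}, the set $C^\circ=C\cap\cT^\circ_{u,v}$ is connected, dense in $C$, and contained in every $\cT_a$. So each ratio $\Delta_{b[k]}/\Delta_{a[k]}$ with $a,b\in[u,v]$ has constant sign on $C^\circ$. When $b$ covers $a$, this sign is positive: either $a[k]=b[k]$, or Lemma~\ref{lem:edge} and continuity apply. The Hasse diagram of $[u,v]$ is connected, so all these ratios are positive. Taking closures gives $C\subseteq\cT^{\ge0}_{u,v}$.

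For each subinterval, $C\cap\cT^\circ_{a,b}\subseteq\cT^{>0}_{a,b}$ is an inclusion of open balls of the same dimension. The smaller set is open in the larger by invariance of domain, and closed in it because $C$ is compact. So the two are equal. Therefore $\Phi$ restricts to a cell-preserving homeomorphism $\cT^{\ge0}_{u,v}\to R^{\ge0}_{w_u,w_v}$, and Theorem~\ref{thm:BH} finishes the proof.
\end{proof}

\section{Curve Neighborhoods of Arbitrary Degree}\label{sec:wild}

By Proposition~\ref{prop:jet}, every two-point curve neighborhood is the closure of the projection of a variety with rational singularities. Here we show that the projection can be badly behaved, by encoding a classical transversal problem in it.

\subsection{The Construction}
Fix integers $1\le r<s$ and $h\ge r+2$, and put $l=s-r$ and $m=l+h$. Split $\C^n=H_0\oplus H_1\oplus\dots\oplus H_{m+1}$ into consecutive coordinate blocks with
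\[\dim H_0=\dim H_{m+1}=m,\qquad \dim H_k=\begin{cases}m-2&1\le k\le s,\\ m-1&s<k\le m.\end{cases}\]
Thus $n=m^2+m-s$. For $1\le k\le m$ let $F_k=\bigoplus_{i<k}H_i$ and $F^k=\bigoplus_{i>k}H_i$. In $X=\fl(l,m;n)$, consider
\begin{align*}
\Omega_u&=\{(x_l\subset x_m):\dim(x_m\cap F^k)\ge m-k+1\text{ for all }k\},\\
X'&=\{(x_l\subset x_m):\dim(x_m\cap F_k)=k\text{ for all }k,\text{ and }x_l\subset F_s\}.
\end{align*}
The first is an opposite Schubert variety. The second is locally closed, irreducible and $B$-stable, so its closure is a Schubert variety $X_v$. Take $d=(l,m)$ and $\Gamma=\Gamma_d(\Omega_u,X_v)$.

Write $\C^m=\C^l\oplus\C^h$. An injective map $M:\C^m\to\C^n$ has blocks $M_k:\C^m\to H_k$, and it defines a flag $x(M)=(M\C^l\subset M\C^m)$. Let $D\subseteq(\P^{m-1})^m$ be the set of tuples $(c_1,\dots,c_m)$ such that the projections of $c_1,\dots,c_s$ to $\C^h$ span a space of dimension at most $r$. This determinantal variety is irreducible. Its general point is a basis with $\C^l\subset\langle c_1,\dots,c_s\rangle$. Put
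\begin{align*}
\cJ&=\{(M,c):M\text{ injective},\ c\in D,\ M_kc_k=0\text{ for }1\le k\le m\},\\
\cJ'&=\{(M,f):M\text{ injective},\ f\in GW_d(\Omega_u,X_v),\ \ev_3(f)=x(M)\}.
\end{align*}
The first is open in a vector bundle over $D$, and the second is a frame bundle over $GW_d(\Omega_u,X_v)$. So both are irreducible. Both are proper over the space of injective maps $M$.

\begin{prop}\label{prop:model}
$\cJ$ and $\cJ'$ are birational over the space of injective maps $M$. In particular, $x(M)\in\Gamma$ if and only if $(M,c)\in\cJ$ for some $c$.
\end{prop}
\begin{proof}
Let $(M,c)\in\cJ$ be general. Since $Mc_k\in F^k\oplus F_k$, there is a unique decomposition $M=M'+M''$ with $M'c_k\in F^k$ and $M''c_k\in F_k$. The pencil $M'+zM''$ has the block $zM_0$ in $H_0$ and the block $M_{m+1}$ in $H_{m+1}$. Both $M_0$ and $M_{m+1}$ are invertible, so the pencil is injective for every $z\in\P^1$. Thus $f(z)=x(M'+zM'')$ has degree $(l,m)$, and $f(1)=x(M)$.

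The vectors $M_kc_i$ with $i\neq k$ are nonzero, by genericity. Triangularity then gives
\begin{equation}\label{eq:flags}
(M'')^{-1}F_k=\langle c_1,\dots,c_k\rangle,\qquad (M')^{-1}F^k=\langle c_k,\dots,c_m\rangle.
\end{equation}
So $f(0)\in\Omega_u$ and $f(\infty)\in X'$, and $(M,f)\in\cJ'$.

To invert this construction, consider the following conditions on $(M,f)\in\cJ'$. First, the domain of $f$ is $\P^1$, and its tautological bundles are $\cO(-1)^l\subset\cO(-1)^m$. In that case $f(z)=x(M'+zM'')$ for a unique pencil with $M'+M''=M$. Second, $f(\infty)\in X'$, and the left sides of \eqref{eq:flags} are two opposite complete flags. These conditions are open, and we have just seen that they can be met.

When they hold, put $c_k=(M'')^{-1}F_k\cap(M')^{-1}F^k$. Then $M_kc_k=0$, and $\C^l\subset\langle c_1,\dots,c_s\rangle$ because $f(\infty)\in X'$. So $(M,c)\in\cJ$, and this defines the inverse rational map. The last statement follows because both varieties have closed image in the space of maps $M$.
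\end{proof}

Let $\cU$ be the open set of maps $M$ such that $M_0,\dots,M_m$ are surjective and $M_1,\dots,M_s$ are injective on $\C^l$. For $k\le s$, let $\Lambda_k(M)\subset\C^h$ be the projection of $\ker M_k$, which has dimension $2$. The map $\Lambda:\cU\to\gr(2,h)^s$ is smooth and surjective, and the map $M\mapsto x(M)$ is smooth.

A \emph{transversal} of $(\Lambda_1,\dots,\Lambda_s)$ is an $r$-dimensional subspace of $\C^h$ that meets each $\Lambda_k$ nontrivially. Let $\cK\subseteq\gr(2,h)^s$ be the set of tuples that have one. Proposition~\ref{prop:model} says that, for $M\in\cU$,
\begin{equation}\label{eq:trans}
x(M)\in\Gamma\iff\Lambda(M)\in\cK.
\end{equation}

\subsection{Singularities, Hardness and Degrees}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
(1) Take $(r,h,s)=(2,4,6)$, so that $X=\fl(4,8;66)$. Then $\cK$ is the variety of six lines in $\P^3$ with a common transversal line. It is the image of the incidence variety, which is irreducible of dimension $4+6\cdot3=22$.

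Choose two skew lines, and six general lines meeting both. Four general lines have exactly two transversals, so this point of $\cK$ has exactly two preimages. Near it, the map from the incidence variety is finite, and $\cK$ is the union of two analytic germs of pure dimension $22$. Their intersection consists of tuples with two skew transversals, so it has dimension at most $8+6\cdot2=20$. Hence $\cK$ is locally disconnected by removing a subset of codimension at least two. It is therefore not normal, and it is not Cohen--Macaulay by Hartshorne's connectedness theorem \cite{Har}. Both properties are local in the smooth topology, so \eqref{eq:trans} transfers the failure to $\Gamma$.

(2) It is NP-complete to decide whether a graph with $h$ vertices and $s$ edges has a vertex cover of size $r$ \cite{Karp}. The cases excluded by $1\le r<s$ and $h\ge r+2$ are trivial. For $1\le k\le s$, let $M_k$ be the coordinate projection that deletes the two coordinates of $\C^h$ given by the $k$-th edge. For $s<k\le m$, let $M_k$ delete the last coordinate. Let $M_0$ and $M_{m+1}$ be identity matrices.

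Then $M\in\cU$ is a $0/1$ matrix of polynomial size, and the $\Lambda_k(M)$ are the coordinate planes of the edges. Their transversals form a closed torus-stable subset of $\gr(r,h)$. If this subset is nonempty, it contains a coordinate subspace, and such a subspace is a vertex cover. By \eqref{eq:trans}, $x(M)\in\Gamma$ exactly when a vertex cover of size $r$ exists.

(3) Take $h=r+2$ and $s=2r$. Meeting a fixed $\Lambda_k$ is a Schubert divisor in $\gr(r,r+2)$. So a general tuple has $\deg\gr(r,r+2)=\frac1{r+1}\binom{2r}r$ transversals. By Kleiman transversality, each of them meets each $\Lambda_k$ in a line and is spanned by these lines. For general $M$, the transversals thus correspond bijectively to the points of $\cJ$ over $M$. By Proposition~\ref{prop:model}, $\Gamma=X$ and $\ev_3$ has the stated degree.

It remains to pass to complete flags. Let $\pi:\fl_n\to X$ be the projection. Define $d'$ by $d'_l=l$, $d'_m=m$, and $d'_k=2n$ for all other $k$. We claim that
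\[\Gamma_{d'}(\pi^{-1}\Omega_u,\pi^{-1}X_v)=\pi^{-1}\Gamma.\]
Projecting curves gives one inclusion. For the other, a general curve $x(M'+zM'')$ lifts to $\fl_n$ with degree at most $m$ in every step. Indeed, use the columns of the pencil, followed by general constant vectors. Any two points in a fiber of $\pi$ are joined inside that fiber by a chain of lines of degree at most $n$ in every step. Attach such a chain at $z=1$, and add further lines in the fiber to reach degree $d'$. This shows that the left side contains a dense subset of $\pi^{-1}\Gamma$, which proves the claim.

Now (1) holds in $\fl_n$ because $\pi$ is smooth. For (2), complete $M$ to an invertible $0/1$ matrix using the last $n-m$ standard basis vectors.
\end{proof}

The excess $d-d_{u,v}$ in these examples is large. We do not know how small it can be, and we do not claim that tameness is necessary in each individual case.

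\begin{prob}
Classify the flag varieties in which every two-point curve neighborhood has rational singularities.
\end{prob}

\end{document}
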